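\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Four-dimensional state sums\\ are group orbifolds}
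\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all invariants of closed oriented 4-manifolds that are computed by finite state sums. We prove that
(i)~a state sum which is independent of the triangulation is a linear combination of partition functions of finite gauge theories, each twisted by a bordism character and by the Euler characteristic, and that
(ii)~in characteristic zero the same holds for the partition function of any semisimple TQFT, in particular of any unitary one.
In~(i) the field is arbitrary, and the weights are not assumed to satisfy any local identity. It follows that no state sum detects an exotic smooth structure. Moreover, neither state sums nor semisimple TQFTs distinguish $S^4$ from a homology sphere whose fundamental group has no non-trivial finite quotient.
\end{abstract}

\tableofcontents

\section{Introduction and summary}

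Turaev and Viro \cite{TV} obtained invariants of 3-manifolds by labelling the simplices of a triangulation, multiplying local weights, and summing over all labels. Crane and Frenkel \cite{CF} proposed to do the same in dimension four, hoping to arrive at a combinatorial version of Donaldson--Floer theory. Many 4-dimensional state sums have been built since, from groups, 2-groups, ribbon categories, crossed braided categories and fusion 2-categories \cite{DW,Ye,CY,Cu,Ma,DR}. This leaves two basic questions. Can \textsl{some} state sum see smooth structure? And can some state sum compute anything other than the partition function of a gauge theory with finite gauge group?

Carqueville, Runkel and Schaumann \cite{CRS1,CRS} put state sums and finite gauge theories on a common footing. Both are \textsl{orbifolds}, obtained by filling a manifold with a network of defects dual to a triangulation. A state sum is such a network in the trivial theory, hence a closed diagram of linear maps. A group orbifold is a network labelled by a finite group. In dimension three, which is the subject of \cite{CRS}, the first construction goes far beyond gauge theory. We prove that in dimension four it does not, and so we answer both questions in the negative.

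\smallskip

To state the result, let $\Pi(M)$ be the fundamental group of the oriented frame bundle of a connected closed oriented 4-manifold~$M$, and let $\iota\in\Pi(M)$ be the class of a full rotation. A \textsl{gauge datum} $\G=(G,z,\omega,\lambda)$ consists of a finite group~$G$, a central element~$z$ with $z^2=1$, a bordism character~$\omega$ (see Section~\ref{sec:group}) and a non-zero scalar~$\lambda$. We set
\begin{equation}\label{eq:S}
S_\G(M)=\lambda^{\chi(M)}\sum_{\substack{P\colon\Pi(M)\to G\\ P(\iota)=z}}\omega(M,P)\,,
\end{equation}
where $P$ runs over homomorphisms. For $z=1$ the number $S_\G(M)/|G|$ is a Dijkgraaf--Witten invariant, multiplied by exponentials of the Euler characteristic and the signature. For $z\neq1$ the sum is over $\mathrm{Spin}\times_{\Z_2}G$-structures. Our first result, which is Theorem~\ref{thm:A} below, reads as follows.

\medskip
\noindent\textbf{Theorem A. }
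Let $Z$ be a finite state sum whose value on a closed oriented 4-manifold does not depend on the triangulation. Then, on connected manifolds, $Z$ is a finite linear combination of invariants~$S_\G$. In characteristic zero it is a finite sum of invariants $S_\G/|G|$.
\medskip

Only the numbers $Z(M)$ are required to be invariant here. The weights need not satisfy Pachner identities, and they need not come from a category or define a TQFT. The second result (Theorem~\ref{thm:B}) concerns TQFTs that need not come from a state sum.

\medskip
\noindent\textbf{Theorem B. }
In characteristic zero, the partition function of a semisimple oriented 4-dimensional TQFT is, on connected manifolds, a finite sum of invariants $S_\G/|G|$. This applies to all unitary TQFTs.
\medskip

The closest earlier result is due to Reutter \cite{Re}, and it extends a theorem of Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{FK} on unitary theories. Reutter proved that semisimple TQFTs cannot separate manifolds which become diffeomorphic after adding the same number of copies of $S^2\times S^2$. He also showed that unitary and once-extended TQFTs are semisimple, and he evaluated such theories on simply connected manifolds. Reutter and Schommer-Pries \cite{RS} used generalised Dijkgraaf--Witten theories to prove a converse for finite fundamental groups. Theorem~A removes the assumption that there is a semisimple TQFT behind the state sum. Both of our theorems also replace stable invariance by a formula that holds for every fundamental group. The formula is strictly stronger, as Example~\ref{ex:Higman} shows.

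That $(3+1)$-dimensional topological orders should be finite gauge theories was argued by Lan, Kong and Wen \cite{LKW,LW}. Categorical forms of this statement were established by Johnson-Freyd \cite{JF} and in the classification of fusion 2-categories \cite{DH}. Those results start from a higher category of operators, whereas we start from a function on closed manifolds. We know of no earlier proof of Theorem~A or Theorem~B.

\smallskip

The proof has two independent parts. In Section~\ref{sec:components} we evaluate a state sum on the cyclic covers of $S^4$ branched along a torus. The resulting numbers are traces of powers of matrices, while the covers contain more and more summands $S^2\times S^2$. Comparing the two facts shows that $Z$ is a combination of invariants which are multiplicative under connected sum and non-zero on $S^2\times S^2$. Writing branched covers as traces is the replica trick of statistical mechanics, see e.\,g.\ \cite{CC}.

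In Section~\ref{sec:recognition} we prove that such an invariant is a multiple of some~$S_\G$, provided that certain ranks grow at most exponentially. The algebras used there are instances of the universal construction \cite{BHMV}. The way we extract~$G$ from a maximal character is modelled on the characterisation of graph homomorphism counts by Freedman, Lov\'asz and Schrijver \cite{FLS}, see also \cite{Sc}. Organising surgeries by the fundamental group and~$w_2$ is an idea of Kreck \cite{Kr}. Section~\ref{sec:main} combines the two parts and draws consequences.

\medskip

Throughout, $\Bbbk$ is an algebraically closed field, of any characteristic unless we say otherwise. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientations. In dimension four we identify smooth and PL manifolds.

\section{State sums and group orbifolds}

This section fixes the two classes of invariants that we compare, and it collects the facts about surgery that we need. We write $\M$ for the commutative monoid of diffeomorphism classes of connected closed 4-manifolds under connected sum, and we put $Q:=S^2\times S^2$. Functions on~$\M$ are extended linearly to the monoid algebra $\Bbbk[\M]$. A function $\zeta\colon\M\to\Bbbk$ is \textsl{multiplicative} if $\zeta(S^4)=1$ and $\zeta(M\cs M')=\zeta(M)\zeta(M')$.

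\subsection{State sums as defect networks}

An \textsl{ordered triangulation} is a combinatorial triangulation by a simplicial complex, together with a total order of the vertices.

\begin{definition}\label{def:ss}
A \textsl{state sum model} consists of a finite set~$L$ and weight functions $a_0,a_1,a_2,a_3,a_4^+,a_4^-$. The function with index~$d$ assigns a scalar to every labelling of all faces of the standard $d$-simplex by elements of~$L$. For an ordered triangulation~$T$ of a closed 4-manifold we put
\[
Z(T)=\sum_{\ell\colon\{\text{simplices of }T\}\to L}\ \prod_{\sigma\in T}a_{\dim\sigma}(\ell|_\sigma)\,.
\]
On a 4-simplex we use $a_4^+$ if its vertex order agrees with the orientation, and $a_4^-$ otherwise. We call $Z$ a \textsl{state sum invariant} if $Z(T)$ depends only on the diffeomorphism class of the manifold.
\end{definition}

Admissibility conditions are encoded by vanishing weights, and tensor contractions by letting labels run over bases. Thus the definition covers the models of \cite{DW,Ye,CY,Cu,Ma,DR}. In the language of \cite{CRS1,CRS}, the number $Z(T)$ is the value of the trivial theory on the network dual to~$T$. We do not impose the constraints that define an orbifold datum.

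Such a network can be cut along any subcomplex. We measure the cost of cutting along the 3-manifolds
\[
Y_r:=\partial V_r=\#^r(S^1\times S^2)\,,\qquad V_r:=\natural^r(S^1\times D^3)\,,\qquad Y_0=S^3\,.
\]

\begin{definition}
For $\zeta\colon\M\to\Bbbk$, let $\rk_r(\zeta)$ be the rank of the matrix with entries $\zeta(X\cup_{Y_r}X')$. Here $X$ and $X'$ run over connected 4-manifolds with boundary identified with $Y_r$ and $-Y_r$, respectively. We say that $\zeta$ has \textsl{exponentially bounded rank} if there is a constant~$C$ with $\rk_r(\zeta)\leqslant C^{r+1}$ for all $r\geqslant0$.
\end{definition}

\begin{lemma}\label{lem:rank}
Every state sum invariant has exponentially bounded rank.
\end{lemma}

\begin{proof}
There are ordered triangulations of $Y_r$ with at most $c(r+1)$ simplices, for some constant~$c$. Extend such a triangulation over each~$X$ and each~$X'$, in such a way that $Y_r$ is a full subcomplex whose vertices come first. For a fixed labelling of~$Y_r$, the sum over the remaining labels is a product of a factor that depends on~$X$ and a factor that depends on~$X'$. Hence $\rk_r(Z)\leqslant|L|^{c(r+1)}$.
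\end{proof}

\subsection{Surgery and the frame bundle}

A connected closed 4-manifold~$M$ is \textsl{pointed} if it comes with a point of its oriented frame bundle $\Fr M$. We put $\Pi(M):=\pi_1(\Fr M)$. The image~$\iota$ of the generator of $\pi_1(\mathrm{SO}(4))$ is central, it satisfies $\iota^2=1$, and $\Pi(M)/\langle\iota\rangle=\pi_1(M)$. It may happen that $\iota=1$. For example,
\[
U_r:=\#^r(S^1\times S^3)\qquad\text{has}\qquad E_r:=\Pi(U_r)=F_r\times\langle\iota\rangle\,,
\]
where $F_r$ is free on generators $t_1,\dots,t_r$ and $\iota$ has order two.

Homotopic circles in a 4-manifold are isotopic. Therefore isotopy classes of embeddings $S^1\times D^3\to M$ correspond to conjugacy classes in $\Pi(M)$. We normalise the correspondence so that the class of~$g$ is the one that dies over the core disc of the 2-handle attached along the embedding. We write $M/g$ for the result of this surgery. Isotopies of circles can be kept away from the base point, so $M/g$ is a well-defined pointed manifold with a map $\Pi(M)\to\Pi(M/g)$.

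\begin{lemma}\label{lem:surgery}
The following hold, and all diffeomorphisms below are compatible with the natural maps between the groups~$\Pi$.
\begin{enumerate}
\item $\Pi(M\cs M')$ is the pushout of $\Pi(M)$ and $\Pi(M')$ that identifies the two elements~$\iota$. The group $\Pi(M/g)$ is the quotient of $\Pi(M)$ by the normal closure of~$g$.
\item Surgeries commute with each other and with connected sums.
\item $M/1\cong M\cs Q$.
\item If $g\in\Pi(M)$, then $(M\cs U_1)/(t_1g)\cong M$.
\end{enumerate}
Moreover, for every $v\in\Pi(M)$ there is a pointed self-diffeomorphism of $M\cs M'$ that fixes the image of $\Pi(M)$ and conjugates the image of $\Pi(M')$ by~$v$.
\end{lemma}

\begin{proof}
These are standard facts of handle theory, cf.\ \cite[Ch.\,4\,\&\,5]{GS}. Part~(i) is van Kampen's theorem for the frame bundles. Part~(ii) holds because circles can be chosen disjoint. Part~(iii) is surgery on a small unknotted circle, with the framing that extends over a disc. In~(iv) the circle meets the belt sphere of the 1-handle once, so the two handles cancel. For the last claim, slide the summand~$M'$ along a loop of frames in~$M$.
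\end{proof}

We write $M/K$ for surgery on all elements of a finite list~$K$, and $M/(g_i=h_i)$ for surgery on the elements $g_ih_i^{-1}$. If $K$ and $K'$ have the same normal closure, then computing $M/(K,K')$ in two orders gives
\begin{equation}\label{eq:closure}
(M/K)\cs|K'|\,Q\;\cong\;(M/K')\cs|K|\,Q\,.
\end{equation}
So, up to summands~$Q$, manifolds can be manipulated like group presentations: we may replace relations by equivalent ones, and by~(iv) we may eliminate generators.

\subsection{Group orbifolds}\label{sec:group}

Let $G$ be a finite group and let $z\in G$ be central with $z^2=1$. A \textsl{$(G,z)$-structure} on a manifold of dimension at least four is a principal $G$-bundle over its oriented frame bundle, with monodromy~$z$ along the non-trivial loop in each fibre. On a pointed~$M$, isomorphism classes of such structures are conjugacy classes in
\[
\Hom_z(\Pi(M),G):=\big\{P\in\Hom(\Pi(M),G)\,\big|\,P(\iota)=z\big\}\,.
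\]
Let $\Omega(G,z)$ be the bordism group of closed 4-manifolds with $(G,z)$-structure. A \textsl{bordism character} is a homomorphism $\omega\colon\Omega(G,z)\to\Bbbk^\times$. This completes the definition of gauge data and of the invariants $S_\G$ in~\eqref{eq:S}.

For $z=1$ we have $\Omega(G,1)=\Omega_4^{\mathrm{SO}}(BG)\cong\Z\oplus H_4(G;\Z)$. In that case $\omega$ is given by an exponential of the signature and a class in $H^4(G;\Bbbk^\times)$. In general $\lambda^\chi\omega$ is the partition function of an invertible theory, and $S_\G/|G|$ is the result of gauging~$G$.

The manifolds $S^4$, $Q$ and $S^1\times S^3$ bound with each of their structures. Hence
\begin{equation}\label{eq:values}
S_\G(S^4)=\lambda^2\,,\qquad S_\G(Q)=\lambda^4\,,\qquad S_\G(S^1\times S^3)=|G|\,.
\end{equation}

\section{Multiplicative components of a state sum}\label{sec:components}

In this section $Z$ is a state sum invariant. We split it into multiplicative invariants and show that none of them vanishes on~$Q$. The tool is the evaluation of the network on branched covers.

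\subsection{Networks on branched covers}

Consider the unit sphere $S^4\subset\mathbb C\times\mathbb C\times\mathbb R$ and the function
\[
f(p_1,p_2,\tau)=|p_1|^2-|p_2|^2+\mathrm i\tau\,.
\]
Its zero set~$F$ is a torus, which bounds the solid torus $H=f^{-1}((-\infty,0])$. Let $\Sigma_m$ be the $m$-fold cyclic cover of $S^4$ branched along~$F$. It is obtained by cutting $m$ copies of $S^4$ open along~$H$ and gluing them cyclically. Away from~$F$ it is the space of pairs $(p,y)\in S^4\times\mathbb C$ with $y^m=f(p)$. Note that $\Sigma_1=S^4$.

\begin{lemma}\label{lem:cover}
For $m\geqslant2$, the manifold $\Sigma_m$ has $\lfloor2m/3\rfloor$ copies of~$Q$ as connected summands.
\end{lemma}

\begin{proof}
The 2-spheres $\{p_1=0\}$ and $\{p_2=0\}$ form the standard twin of Montesinos \cite{Mo}. They are disjoint from~$F$ and have trivial normal bundles. They meet transversely in the two poles, where $f=\pm\mathrm i$, and nowhere else. On the first sphere $\arg f$ ranges over $[\pi/2,3\pi/2]$, and on the second over $[-\pi/2,\pi/2]$.

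Their preimage in $\Sigma_m$ thus consists of $2m$ embedded spheres with trivial normal bundles, on which $\arg y$ ranges over consecutive intervals of length $\pi/m$. These spheres form a necklace: neighbours meet transversely in one point, and all other pairs are disjoint. By omitting every third sphere we find $\lfloor2m/3\rfloor$ mutually disjoint pairs of neighbours. A regular neighbourhood of such a pair is a punctured $S^2\times S^2$.
\end{proof}

\begin{proposition}\label{prop:trace}
There are a finite-dimensional vector space~$W$, finitely many scalars~$\kappa_b$ and linear maps $R_b\colon\Bbbk[\M]\to\End(W)$ such that
\begin{equation}\label{eq:trace}
Z(\Sigma_m\cs M_1\cs\cdots\cs M_m)=\sum_b\kappa_b\,\tr\big(R_b(M_1)\cdots R_b(M_m)\big)
\end{equation}
for all $m\geqslant1$ and all $M_1,\dots,M_m\in\M$.
\end{proposition}

\begin{proof}
Fix an ordered triangulation~$T$ of $S^4$ in which $F$ and $H$ are full subcomplexes, and which has a 4-simplex~$\Delta$ disjoint from~$H$. For each $M\in\M$, choose a triangulation of~$M$, remove one open 4-simplex, and glue the rest into~$T$ in place of~$\Delta$. Place the new vertices last in the order. Cutting the result open along~$H$ gives a complex $T_M$ that contains two copies $H^-$ and $H^+$ of~$H$, which meet in~$F$.

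Now glue $T_{M_1},\dots,T_{M_m}$ cyclically, identifying $H^+$ in each piece with $H^-$ in the next. Because $F$ is full, every simplex of~$T$ that is not in~$F$ has a vertex outside~$F$, and a lift of the simplex is determined by the lift of that vertex. So the result is a simplicial complex, and it triangulates $\Sigma_m\cs M_1\cs\cdots\cs M_m$. Order the lifts of the vertices of~$T$ compatibly with their order in~$T$, and then append the new vertices of each piece. Every simplex then carries the same vertex order as in its piece.

Let $b$ run over the labellings of~$F$, and let $\kappa_b$ be the product of the weights of the simplices of~$F$. Let $W$ have a basis indexed by the labellings of the simplices of~$H$ that are not in~$F$. Given such labellings of $H^-$ and $H^+$, define the corresponding matrix entry of $R_b(M)$ as follows: multiply the weights of all simplices of $T_M$ that are not in~$H^+$, and sum over the labels of the simplices outside $H^-\cup H^+$. Every simplex of the glued complex lies either in~$F$ or, for exactly one~$i$, in $T_{M_i}$ but not in its copy of~$H^+$. This gives~\eqref{eq:trace}.
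\end{proof}

\subsection{Decomposition}

\begin{proposition}\label{prop:decomp}
There are finitely many multiplicative invariants $\zeta_j$ and scalars $c_j\neq0$ such that $Z=\sum_jc_j\zeta_j$ on~$\M$. Every $\zeta_j$ has exponentially bounded rank and satisfies $\zeta_j(Q)\neq0$.
\end{proposition}

\begin{proof}
Let $A$ be the quotient of $\Bbbk[\M]$ by the ideal of all~$a$ such that $Z(aa')=0$ for all~$a'$. This is a commutative algebra of dimension at most $\rk_0(Z)$, which is finite by Lemma~\ref{lem:rank}.

Suppose that $a\in\Bbbk[\M]$ satisfies $(aQ)^N=0$ in~$A$ for some $N\geqslant1$. By Lemma~\ref{lem:cover}, for $m\geqslant2N$ the element $\Sigma_m\,a^m$ is a multiple of $(aQ)^N$, so $Z(\Sigma_m\,a^m)=0$. On the other hand, \eqref{eq:trace} is multilinear, and hence
\[
Z(\Sigma_m\,a^m)=\sum_b\kappa_b\,\tr\big(R_b(a)^m\big)=\sum_{\mu\neq0}n_\mu\,\mu^m\qquad\text{for all }m\geqslant1\,.
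\]
Here $\mu$ runs over the non-zero eigenvalues of the matrices $R_b(a)$, and the scalars $n_\mu$ do not depend on~$m$. Since the sum vanishes for all large~$m$, the Vandermonde determinant shows that all $n_\mu$ are zero. For $m=1$ we obtain $Z(a)=0$. The same argument applies to $aa'$ for every~$a'$, so $a=0$ in~$A$.

It follows that $A$ has no non-zero nilpotent elements, and that $Q$ is not a zero divisor in~$A$. Thus $A=\bigoplus_j\Bbbk e_j$ for orthogonal idempotents~$e_j$. The coordinate functions $\zeta_j$ are multiplicative, and $\zeta_j(Q)\neq0$. We have $Z=\sum_jc_j\zeta_j$ with $c_j=Z(e_j)$, and $c_j\neq0$ by the definition of~$A$.

Finally, $c_j\zeta_j(X\cup X')=Z((e_j\cs X)\cup X')$, where $e_j$ is represented by a linear combination of manifolds. So $\rk_r(\zeta_j)\leqslant\rk_r(Z)$.
\end{proof}

Unbranched covers give information on the coefficients.

\begin{lemma}\label{lem:integer}
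If $\operatorname{char}\Bbbk=0$, then $c_j\,\zeta_j(S^1\times S^3)$ is a non-negative integer.
\end{lemma}

\begin{proof}
For each $M\in\M$, triangulate $M$ minus two open balls so that both boundary components are copies of the boundary of the standard 4-simplex. Use collars thick enough that cyclic gluings are again simplicial complexes, and place the boundary vertices first. As in Proposition~\ref{prop:trace} we obtain matrices $R(M)$, indexed by labellings of the boundary spheres, with
\[
Z\big((S^1\times S^3)\cs M_1\cs\cdots\cs M_m\big)=\tr\big(R(M_1)\cdots R(M_m)\big)\qquad\text{for }m\geqslant1\,.
\]
If $a\in\Bbbk[\M]$ represents~$e_j$, then $\tr(R(a)^m)=c_j\zeta_j(S^1\times S^3)$ for all $m\geqslant1$. By the Vandermonde determinant, this number is the multiplicity of the eigenvalue~$1$ of $R(a)$.
\end{proof}

\section{Recognising a group orbifold}\label{sec:recognition}

This section does not refer to state sums. Its purpose is to prove the following criterion.

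\begin{theorem}\label{thm:recognition}
Let $\zeta\colon\M\to\Bbbk$ be multiplicative and of exponentially bounded rank, with $\zeta(Q)\neq0$. Then $\zeta=\lambda^{-2}S_\G$ for some gauge datum $\G=(G,z,\omega,\lambda)$.
\end{theorem}

Choose $\lambda$ with $\lambda^2=\zeta(Q)$ and replace $\zeta$ by $\lambda^{2-\chi}\zeta$. The new invariant is multiplicative, because $\chi-2$ is additive under connected sums. It has the same ranks, because $\chi(X\cup_{Y_r}X')=\chi(X)+\chi(X')$. For the rest of the section we may therefore assume that
\[
\zeta(Q)=1\qquad\text{and}\qquad\rk_r(\zeta)\leqslant C^{r+1}\,.
\]
We have to find $G$, $z$ and $\omega$ such that $\zeta(M)=\sum_P\omega(M,P)$.

\subsection{Algebras of marked manifolds}

\begin{definition}
An \textsl{$r$-marking} of a pointed manifold~$M$ is a homomorphism $\psi\colon E_r\to\Pi(M)$ with $\psi(\iota)=\iota$. Let $\M_r$ be the set of pairs $(M,\psi)$, up to pointed diffeomorphisms that respect the marking and up to $(M,\psi)\sim(M\cs Q,\psi)$. The \textsl{product} of two such pairs is
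\[
(M,\psi)\cdot(M',\psi'):=\Big((M\cs M')\big/\big(\psi(t_i)=\psi'(t_i)\big)_{i\leqslant r}\,,\ \psi\Big)\,.
\]
For $u\in E_r$ we put $\delta_u:=(U_r/u,\mathrm{id})\in\M_r$.
\end{definition}

Here and below, a marking keeps its name when we compose it with the natural map to a connected sum or a quotient. By~\eqref{eq:closure} the product is commutative and associative. By Lemma~\ref{lem:surgery}(iv) it has the unit $(U_r,\mathrm{id})$, and
\begin{equation}\label{eq:delta}
\delta_u\cdot(M,\psi)=(M/\psi(u),\psi)\,.
\end{equation}
In particular, multiplication by $\delta_u$ fixes $(M,\psi)$ whenever $\psi(u)=1$. Hence $\delta_1=1$, each $\delta_u$ is idempotent, and
\begin{equation}\label{eq:normal}
\delta_u\delta_{u'}\delta_{u''}=\delta_u\delta_{u'}\qquad\text{if $u''$ lies in the normal closure of $\{u,u'\}$.}
\end{equation}

Since $\zeta(Q)=1$, the formula $\zeta(M,\psi):=\zeta(M)$ defines a function on~$\M_r$. We set
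\[
A_r:=\Bbbk[\M_r]\big/\big\{a\,\big|\,\zeta(aa')=0\text{ for all }a'\in\Bbbk[\M_r]\big\}\,.
\]
This is a commutative unital algebra. Multiplicativity of~$\zeta$ gives $A_0=\Bbbk$.

\begin{lemma}\label{lem:dim}
We have $\dim A_r\leqslant C^{r+1}$.
\end{lemma}

\begin{proof}
Fix an oriented trivialisation of the tangent bundle of~$V_r$. It lifts $\pi_1(V_r)=F_r$ to the frame bundle, so an orientation-preserving embedding $V_r\to M$ induces a marking. Every marking arises in this way, since we can choose the loops and their framings freely. Similarly, after reversing one vector of the trivialisation, every marking of~$M'$ is induced by an orientation-reversing embedding $V_r\to M'$.

Attach $V_r\times[0,1]$ to $(M\sqcup M')\times[0,1]$ along these two embeddings. This amounts to attaching one 1-handle and $r$ handles of index two. The 1-handle produces $M\cs M'$. The trivialisation extends over $V_r\times[0,1]$, so the 2-handles perform the surgeries on $\psi(t_i)\psi'(t_i)^{-1}$. The new boundary is
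\[
(M\setminus\mathring V_r)\cup_{Y_r}(M'\setminus\mathring V_r)\,,
\]
and this manifold therefore underlies the product $(M,\psi)\cdot(M',\psi')$. Its first piece depends only on $(M,\psi)$, and its second only on $(M',\psi')$. Hence the form $\zeta(aa')$ has rank at most $\rk_r(\zeta)$.
\end{proof}

Next we relate different values of~$r$. Regard $E_r$ as a subgroup of $E_{r+n}$, and let $t_{r+1},\dots,t_{r+n}$ be the generators of a copy of~$U_n$. Define linear maps
\begin{align*}
J&\colon\Bbbk[\M_r]\to\Bbbk[\M_{r+n}]\,,&(M,\psi)&\mapsto(M\cs U_n,\psi*\mathrm{id})\,,\\
\res&\colon\Bbbk[\M_{r+n}]\to\Bbbk[\M_r]\,,&(M,\psi)&\mapsto(M,\psi|_{E_r})\,.
\end{align*}
For $\bw=(w_1,\dots,w_n)\in E_r^n$ put
\[
\varepsilon_\bw:=\prod_{i=1}^n\delta_{t_{r+i}w_i^{-1}}\in\M_{r+n}\,,\qquad p_\bw(b):=\res(\varepsilon_\bw b)\,.
\]
For $u\in E_{r+n}$, let $u(\bw)\in E_r$ be the result of substituting $w_i$ for $t_{r+i}$.

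\begin{lemma}\label{lem:maps}
The maps $J$, $\res$ and $p_\bw$ descend to the algebras $A_r$ and $A_{r+n}$, and the following hold.
\begin{enumerate}
\item $J$ is a unital algebra map, and $J(\delta_u)=\delta_u$ for $u\in E_r$.
\item $\res(J(a)\,b)=a\,\res(b)$.
\item $p_\bw$ is a unital algebra map, and $p_\bw(\delta_u)=\delta_{u(\bw)}$ for $u\in E_{r+n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work in the monoid algebras. In the products $J(a)J(a')$ and $J(a)b$, the generators of one copy of $U_n$ can be eliminated by Lemma~\ref{lem:surgery}(iv). This proves (i) and~(ii). Since $\zeta\circ\res=\zeta$, part~(ii) gives $\zeta(J(a)b)=\zeta(a\res(b))$. Hence $J$ and $\res$ preserve the ideals of null elements, and all three maps descend.

Eliminating $t_{r+1},\dots,t_{r+n}$ also gives $\res(\varepsilon_\bw)=1$ and $\res(\varepsilon_\bw\delta_u)=\delta_{u(\bw)}$. Now let $b\in\M_{r+n}$, and write $\varepsilon_\bw b=(N,\psi)$. Then $\psi(t_{r+i})=\psi(w_i)$ by~\eqref{eq:delta}, and so
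\[
\varepsilon_\bw\,J(N,\psi|_{E_r})=\big((N\cs U_n)/(t_{r+i}=\psi(w_i)),\ \psi|_{E_r}*\mathrm{id}\big)=(N,\psi)\,.
\]
Thus the algebra map $A_r\to\varepsilon_\bw A_{r+n}$, $a\mapsto\varepsilon_\bw J(a)$, is surjective. By~(ii) it has the left inverse $\res$, so it is an isomorphism with inverse $\res$. Therefore $p_\bw$ is the composite of two unital algebra maps, namely $b\mapsto\varepsilon_\bw b$ and this inverse.
\end{proof}

\subsection{The gauge group}

By a \textsl{character} of $A_r$ we mean a unital algebra map $x\colon A_r\to\Bbbk$. It takes the value $0$ or~$1$ on each~$\delta_u$. By~\eqref{eq:normal}, the set
\[
K_x:=\{u\in E_r\mid x(\delta_u)=1\}
\]
is a normal subgroup of~$E_r$. We put $G_x:=E_r/K_x$.

\begin{lemma}\label{lem:bound}
For every $r$ and every character $x$ of $A_r$ we have $|G_x|\leqslant C$.
\end{lemma}

\begin{proof}
For $\bw\in E_r^n$, the map $x\circ p_\bw$ is a character of $A_{r+n}$. By Lemma~\ref{lem:maps}(iii), its value on $\varepsilon_{\bw'}$ is $\prod_ix(\delta_{w_iw_i'^{-1}})$. This equals~$1$ if $\bw$ and $\bw'$ have the same image in $G_x^n$, and $0$ otherwise. So $A_{r+n}$ has at least $|G_x|^n$ distinct characters. Lemma~\ref{lem:dim} gives $|G_x|^n\leqslant C^{r+n+1}$ for all~$n$, and the claim follows.
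\end{proof}

There is at least one character, as $A_0=\Bbbk$. From now on we fix $r$ and a character $x$ of $A_r$ for which $|G_x|$ is as large as possible, among all choices of both $r$ and~$x$. We set $G:=G_x$ and let $z\in G$ be the image of~$\iota$. For each $g\in G^n$ we choose a lift $\tilde g\in E_r^n$. The next proposition says that forgetting $n$ marked loops amounts to summing over their holonomies in~$G$.

\begin{proposition}\label{prop:sum}
For all $n\geqslant1$ and $b\in A_{r+n}$,
\begin{equation}\label{eq:sum}
x(\res b)=\sum_{g\in G^n}x\big(p_{\tilde g}(b)\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $e\in A_r$ be the idempotent on which $x$ is~$1$ and all other characters vanish. Let $y$ be a character of $A_{r+n}$ with $y(J(e))=1$. Then $y\circ J=x$, and by Lemma~\ref{lem:maps}(i) we have $K_y\cap E_r=K_x$. So $G\to G_y$ is injective, and by maximality it is bijective. Hence there is exactly one $g\in G^n$ whose image in $G_y^n$ is that of $(t_{r+1},\dots,t_{r+n})$. Equivalently, there is exactly one $g$ with $y(\varepsilon_{\tilde g})=1$.

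In a finite-dimensional commutative algebra, an idempotent on which all characters vanish is zero. It follows that the idempotents $J(e)\varepsilon_{\tilde g}$ are mutually orthogonal, and then that their sum is $J(e)$. Lemma~\ref{lem:maps}(ii) now gives
\[
e\,\res(b)=\res(J(e)\,b)=\sum_g\res\big(J(e)\,\varepsilon_{\tilde g}\,b\big)=\sum_ge\,p_{\tilde g}(b)\,.
\]
Applying $x$ yields~\eqref{eq:sum}.
\end{proof}

\subsection{The bordism character}

Let $M$ be pointed, let $\gamma=(\gamma_1,\dots,\gamma_n)$ be a list of generators of $\Pi(M)$, and let $\bw\in E_r^n$. We define
\[
M[\gamma=\bw]:=\big((U_r\cs M)/(\gamma_i=w_i),\ \mathrm{id}\big)\in\M_r\,,
\]
where the marking comes from~$U_r$. For $P\in\Hom_z(\Pi(M),G)$ we choose lifts $w_i\in E_r$ of the elements $P(\gamma_i)$ and put
\begin{equation}\label{eq:omega}
\omega(M,P):=x\big(M[\gamma=\bw]\big)\,.
\end{equation}

\begin{lemma}\label{lem:omega}
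The number $\omega(M,P)$ does not depend on $\gamma$ and~$\bw$. It has the following properties.
\begin{enumerate}
\item $\omega(M,P)$ is unchanged if $P$ is conjugated by an element of~$G$.
\item $\omega(M\cs M',P*P')=\omega(M,P)\,\omega(M',P')$.
\item $\omega(M/g,P)=\omega(M,P)$ for $g\in\ker P$.
\item $\omega(S^4,P)=1$ and $\omega(S^1\times S^3,P)=1$ for all~$P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two choices can be compared with their concatenation. So it suffices to see that nothing changes if we append a pair $(\gamma',w')$, where $w'$ lifts $P(\gamma')$. Write $\gamma'=u(\gamma)$ for a word~$u$. Modulo the old relations, the new relation is equivalent to $u(\bw)=w'$. By \eqref{eq:closure} and~\eqref{eq:delta}, imposing it multiplies $M[\gamma=\bw]$ by $\delta_{u(\bw)w'^{-1}}$. Since $u(\bw)$ and $w'$ have the same image in~$G$, the character~$x$ is~$1$ on this factor.

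For~(i), the last claim of Lemma~\ref{lem:surgery} shows that $M[\gamma=\bw]$ is unchanged if all $w_i$ are conjugated by the same element of~$E_r$. For~(ii), eliminating one copy of $U_r$ gives
\[
M[\gamma=\bw]\cdot M'[\gamma'=\bw']=(M\cs M')[(\gamma,\gamma')=(\bw,\bw')]\,,
\]
and $x$ is multiplicative. For~(iii), note that $(M/g)[\gamma=\bw]$ is obtained from $M[\gamma=\bw]$ by appending the pair $(g,1)$. For~(iv), use the generator~$\iota$ for $S^4$ and the generators $t_1,\iota$ for $S^1\times S^3$, and lift $z$ to~$\iota$. By Lemma~\ref{lem:surgery}(iii) and~(iv), the resulting element of $\M_r$ is the unit in both cases.
\end{proof}

\begin{proposition}\label{prop:bordism}
Formula~\eqref{eq:omega} defines a bordism character $\omega\colon\Omega(G,z)\to\Bbbk^\times$.
\end{proposition}

\begin{proof}
Any two base frames of $M$ are related by an isotopy. Together with Lemma~\ref{lem:omega}(i), this shows that $\omega(M,P)$ depends only on the isomorphism class of $M$ with its $(G,z)$-structure.

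Let $B$ be a bordism with $(G,z)$-structure between connected manifolds $M$ and~$M'$. After taking connected sums of its components we may assume that $B$ is connected. Choose a handle decomposition of $B$ relative to~$M$ with handles of index $1,2,3,4$ only, attached in this order. Let $N$ be the level between the 2-handles and the 3-handles. Each 1-handle adds a summand $S^1\times S^3$. Each 2-handle performs surgery on an element that dies in the frame bundle of~$B$, and which therefore has trivial holonomy. By Lemma~\ref{lem:omega}(ii)--(iv), $\omega$ takes the same value on $M$ and~$N$. Turning $B$ upside down, we see that it takes the same value on $M'$ and~$N$.

Every bordism class has a connected representative, and sums are represented by connected sums. So $\omega$ is a unital monoid map from the group $\Omega(G,z)$ to $(\Bbbk,\cdot)$. Its values are therefore non-zero.
\end{proof}

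\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
Let $\gamma_1,\dots,\gamma_n$ generate $\Pi(M)$. Consider $b=(U_r\cs M,\psi)\in\M_{r+n}$, where $\psi$ is the identity on $E_r$ and $\psi(t_{r+i})=\gamma_i$. For all $a\in\M_r$ we have $\zeta(a\res b)=\zeta(M)\zeta(a)$, because $\zeta$ is multiplicative. Thus $\res b=\zeta(M)\cdot1$ in~$A_r$. Moreover $p_\bw(b)=M[\gamma=\bw]$. Proposition~\ref{prop:sum} now reads
\begin{equation}\label{eq:almost}
\zeta(M)=\sum_{g\in G^n}x\big(M[\gamma=\tilde g]\big)\,.
\end{equation}

Suppose that $\gamma_i\mapsto g_i$ does not define an element of $\Hom_z(\Pi(M),G)$. Then there is a word $u$ in $n$ letters and~$\iota$ such that $u(\gamma)=1$ in $\Pi(M)$ but $u(\tilde g)\notin K_x$. The marking of $M[\gamma=\tilde g]$ sends $u(\tilde g)$ to~$1$, so this element of $\M_r$ is fixed by $\delta_{u(\tilde g)}$. As $x(\delta_{u(\tilde g)})=0$, the corresponding term in~\eqref{eq:almost} vanishes.

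The remaining terms are indexed by $P\in\Hom_z(\Pi(M),G)$, and they are the numbers $\omega(M,P)$. Hence $\zeta(M)=\sum_P\omega(M,P)$. Undoing the normalisation by $\lambda^{2-\chi}$ completes the proof.
\end{proof}

\begin{remark}
It would not be enough to assume that all ranks are finite. Over~$\mathbb C$, consider $\zeta(M)=2^{-\dim H^1(M;\Z_2)}$. This invariant is multiplicative with $\zeta(Q)=1$. Its ranks are finite by the Mayer--Vietoris sequence, since $H^1(Y_r;\Z_2)$ has finitely many subspaces. But $\zeta(Q)\,\zeta(S^1\times S^3)=1/2$, whereas by~\eqref{eq:values} this product equals $|G|$ for $\lambda^{-2}S_\G$.
\end{remark}

\section{State sums and semisimple TQFTs are group orbifolds}\label{sec:main}

We now prove Theorems A and~B, and we describe what they imply for some specific manifolds.

\subsection{State sums}

\begin{theorem}\label{thm:A}
Let $Z$ be a state sum invariant. There are finitely many gauge data $\G_j=(G_j,z_j,\omega_j,\lambda_j)$ and scalars $\beta_j$ such that
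\[
Z(M)=\sum_j\beta_j\,S_{\G_j}(M)\qquad\text{for all }M\in\M\,.
\]
If $\operatorname{char}\Bbbk=0$, then each $\beta_j$ can be taken to be a positive integer multiple of $1/|G_j|$.
\end{theorem}

\begin{proof}
Write $Z=\sum_jc_j\zeta_j$ as in Proposition~\ref{prop:decomp}. Theorem~\ref{thm:recognition} gives $\zeta_j=\lambda_j^{-2}S_{\G_j}$, and we put $\beta_j=c_j\lambda_j^{-2}\neq0$. By~\eqref{eq:values} we have $c_j\zeta_j(S^1\times S^3)=\beta_j|G_j|$. In characteristic zero this number is non-zero, and it is a non-negative integer by Lemma~\ref{lem:integer}.
\end{proof}

\subsection{Semisimple TQFTs}

In this subsection $\operatorname{char}\Bbbk=0$. By a TQFT we mean a symmetric monoidal functor $\mathcal Z$ from oriented 4-dimensional bordisms to finite-dimensional $\Bbbk$-vector spaces. The space $\mathcal Z(S^3)$ is a commutative Frobenius algebra, with counit~$\epsilon$ say. Removing a ball from $M\in\M$ gives an element $[M]\in\mathcal Z(S^3)$, with $[M\cs M']=[M][M']$ and $\mathcal Z(M)=\epsilon([M])$. In the same way, $\mathcal Z(S^2\times S^1)$ is the Frobenius algebra that the 3-dimensional TQFT $\mathcal Z(-\times S^1)$ assigns to~$S^2$.

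Following \cite{Re}, we call $\mathcal Z$ \textsl{semisimple} if both of these algebras are semisimple. We use two results of that paper. First, a semisimple TQFT is a direct sum of TQFTs with one-dimensional $\mathcal Z(S^3)$, and none of the summands vanishes on $S^2\times S^2$. In other words, $[Q]$ is invertible in $\mathcal Z(S^3)$. Second, unitary TQFTs are semisimple. So Theorem~B is a special case of the following statement.

\begin{theorem}\label{thm:B}
Let $\mathcal Z$ be a TQFT such that $\mathcal Z(S^3)$ is semisimple of dimension~$d$ and $[Q]$ is invertible. Then there are gauge data $\G_1,\dots,\G_d$ such that
\[
\mathcal Z(M)=\sum_{j=1}^d\frac1{|G_j|}\,S_{\G_j}(M)\qquad\text{for all }M\in\M\,.
\]
\end{theorem}

\begin{proof}
Let $e_1,\dots,e_d$ be the primitive idempotents of $\mathcal Z(S^3)$, put $c_j=\epsilon(e_j)\neq0$, and write $[M]=\sum_j\zeta_j(M)e_j$. Then $\mathcal Z=\sum_jc_j\zeta_j$ on~$\M$, each $\zeta_j$ is multiplicative, and $\zeta_j(Q)\neq0$. The number $c_j\zeta_j(X\cup_{Y_r}X')$ is the value of $\mathcal Z$ on $X\cup_{Y_r}X'$ with $e_j$ inserted in a ball in~$X$. It is computed by a pairing on $\mathcal Z(Y_r)$, so $\rk_r(\zeta_j)\leqslant\dim\mathcal Z(Y_r)$.

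Let $h\in\mathcal Z(S^2\times S^1)$ be the element that $\mathcal Z(-\times S^1)$ assigns to the punctured $S^1\times S^2$, and let $\epsilon'$ be the counit of this algebra. Then
\[
\dim\mathcal Z(Y_r)=\mathcal Z(Y_r\times S^1)=\epsilon'(h^r)\,.
\]
So this sequence of integers satisfies a linear recurrence over~$\Bbbk$. It then satisfies one over~$\mathbb Q$, since the existence of a monic recurrence of given length is a system of linear equations with rational coefficients. Hence it grows at most exponentially, and Theorem~\ref{thm:recognition} gives $\zeta_j=\lambda_j^{-2}S_{\G_j}$.

Finally, $[S^1\times S^3]$ is the handle element $\sum_jc_j^{-1}e_j$ of the Frobenius algebra $\mathcal Z(S^3)$. Together with~\eqref{eq:values}, this shows that $c_j\lambda_j^{-2}=1/|G_j|$.
\end{proof}

\subsection{Consequences and examples}

\begin{corollary}\label{cor:exotic}
Let $M,M'\in\M$ be related by an orientation-preserving homeomorphism. Then $Z(M)=Z(M')$ for every state sum invariant~$Z$, over every field.
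\end{corollary}

\begin{proof}
We may pass to the algebraic closure of the field. By a theorem of Gompf \cite{Go}, homeomorphic closed oriented smooth 4-manifolds satisfy $M\cs nQ\cong M'\cs nQ$ for some~$n$. Hence $\zeta_j(M)=\zeta_j(M')$ for each component $\zeta_j$ in Proposition~\ref{prop:decomp}.
\end{proof}

\begin{corollary}\label{cor:finite}
Let $Z$ be a state sum invariant, or the partition function of a semisimple TQFT in characteristic zero. If $\pi_1(M)$ has no non-trivial finite quotient, then $Z(M)$ is determined by the Euler characteristic of~$M$, its signature, and whether it is spin.
\end{corollary}

\begin{proof}
It suffices to treat~$S_\G$. Every $P\in\Hom_z(\Pi(M),G)$ induces the trivial map $\pi_1(M)\to G/\langle z\rangle$, so it takes values in $\langle z\rangle$. If $z=1$, there is exactly one such~$P$, and the class of $(M,P)$ is the image of $[M]\in\Omega_4^{\mathrm{SO}}$. If $z\neq1$, such a~$P$ is a spin structure. It is unique if it exists, because $H^1(M;\Z_2)=0$, and the class of $(M,P)$ is then the image of $[M]\in\Omega_4^{\mathrm{Spin}}$. The signature is injective on both bordism groups.
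\end{proof}

\begin{example}\label{ex:Higman}
Higman's group \cite{Hi} has generators $t_i$ and relations $t_i^{-1}t_{i+1}t_i=t_{i+1}^2$, for $i\in\Z_4$. It is infinite and has no non-trivial finite quotient. Let $M$ be obtained from $U_4$ by surgery on the four relators. Then $H_1(M)=0$ and $\chi(M)=2$, so $M$ is a homology sphere. By Corollary~\ref{cor:finite}, every state sum invariant and every semisimple TQFT in characteristic zero takes the same value on $M$ as on~$S^4$. This does not follow from invariance under stable diffeomorphism, since the fundamental groups differ.
\end{example}

\begin{example}
The case $z\neq1$ is needed even though no spin structure enters Definition~\ref{def:ss}. Over~$\mathbb C$, and with $n_0$ and $n_1$ the numbers of vertices and edges of~$T$, consider
\[
Z(T)=2^{\,n_0-n_1}\sum_{B\in Z^2(T;\Z_2)}(-1)^{\int B\cup B}\,.
\]
By the Wu formula, the sum vanishes unless $M$ is spin. If $M$ is spin, counting cocycles and using Poincar\'e duality gives $Z(M)=2^{\chi(M)-1}\,|H^1(M;\Z_2)|$. Since $|H^1(M;\Z_2)|$ is the number of spin structures, we find $Z=S_\G/2$ for $G=\Z_2$, $z\neq1$, $\omega=1$ and $\lambda=2$.
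\end{example}

\begin{remark}
Theorems \ref{thm:A} and~\ref{thm:B} identify partition functions. They do not assert an isomorphism of TQFTs, and we do not claim that every gauge datum is realised by a state sum. The proof of Theorem~\ref{thm:A} uses that the label set is finite and that the coefficients form a field. It also uses that the weight of a simplex does not depend on the combinatorics of its neighbourhood, a condition that is dropped in the more general models of \cite{BEW}. By Corollary~\ref{cor:exotic}, a combinatorial formula for an invariant that detects exotic smooth structures has to leave this setting.
\end{remark}

\begin{thebibliography}{BHMV}
\small

\bibitem[BEW]{BEW} A.~Bauer, J.~Eisert, C.~Wille, \textsl{Towards topological fixed-point models beyond gappable boundaries}, arXiv:2111.14868.

\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, P.~Vogel, \textsl{Topological quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995).

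\bibitem[CC]{CC} P.~Calabrese, J.~Cardy, \textsl{Entanglement entropy and quantum field theory}, J.~Stat. Mech. (2004), P06002.

\bibitem[CF]{CF} L.~Crane, I.~Frenkel, \textsl{Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases}, J.~Math. Phys. \textbf{35} (1994).

\bibitem[CRS1]{CRS1} N.~Carqueville, I.~Runkel, G.~Schaumann, \textsl{Orbifolds of $n$-dimensional defect TQFTs}, Geom. Topol. \textbf{23} (2019).

\bibitem[CRS2]{CRS} N.~Carqueville, I.~Runkel, G.~Schaumann, \textsl{Orbifolds of Reshetikhin--Turaev TQFTs}, Theory Appl. Categ. \textbf{35} (2020).

\bibitem[Cu]{Cu} S.~X.~Cui, \textsl{Four dimensional topological quantum field theories from $G$-crossed braided categories}, Quantum Topol. \textbf{10} (2019).

\bibitem[CY]{CY} L.~Crane, D.~Yetter, \textsl{A categorical construction of 4D topological quantum field theories}, in: Quantum Topology, World Scientific, 1993.

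\bibitem[DH+]{DH} T.~D\'ecoppet, P.~Huston, T.~Johnson-Freyd, D.~Nikshych, D.~Penneys, J.~Plavnik, D.~Reutter, M.~Yu, \textsl{The classification of fusion 2-categories}, arXiv:2411.05907.

\bibitem[DR]{DR} C.~Douglas, D.~Reutter, \textsl{Fusion 2-categories and a state-sum invariant for 4-manifolds}, arXiv:1812.11933.

\bibitem[DW]{DW} R.~Dijkgraaf, E.~Witten, \textsl{Topological gauge theories and group cohomology}, Comm. Math. Phys. \textbf{129} (1990).

\bibitem[FK+]{FK} M.~Freedman, A.~Kitaev, C.~Nayak, J.~Slingerland, K.~Walker, Z.~Wang, \textsl{Universal manifold pairings and positivity}, Geom. Topol. \textbf{9} (2005).

\bibitem[FLS]{FLS} M.~Freedman, L.~Lov\'asz, A.~Schrijver, \textsl{Reflection positivity, rank connectivity, and homomorphism of graphs}, J.~Amer. Math. Soc. \textbf{20} (2007).

\bibitem[Go]{Go} R.~Gompf, \textsl{Stable diffeomorphism of compact 4-manifolds}, Topology Appl. \textbf{18} (1984).

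\bibitem[GS]{GS} R.~Gompf, A.~Stipsicz, \textsl{4-Manifolds and Kirby Calculus}, Amer. Math. Soc., 1999.

\bibitem[Hi]{Hi} G.~Higman, \textsl{A finitely generated infinite simple group}, J.~London Math. Soc. \textbf{26} (1951).

\bibitem[JF]{JF} T.~Johnson-Freyd, \textsl{On the classification of topological orders}, Comm. Math. Phys. \textbf{393} (2022).

\bibitem[Kr]{Kr} M.~Kreck, \textsl{Surgery and duality}, Ann. of Math. \textbf{149} (1999).

\bibitem[LKW]{LKW} T.~Lan, L.~Kong, X.-G.~Wen, \textsl{Classification of $(3+1)$D bosonic topological orders: the case when pointlike excitations are all bosons}, Phys. Rev.~X \textbf{8} (2018).

\bibitem[LW]{LW} T.~Lan, X.-G.~Wen, \textsl{Classification of $3+1$D bosonic topological orders (II): the case when some pointlike excitations are fermions}, Phys. Rev.~X \textbf{9} (2019).

\bibitem[Ma]{Ma} M.~Mackaay, \textsl{Spherical 2-categories and 4-manifold invariants}, Adv. Math. \textbf{143} (1999).

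\bibitem[Mo]{Mo} J.~M.~Montesinos, \textsl{On twins in the four-sphere~I}, Quart. J.~Math. Oxford \textbf{34} (1983).

\bibitem[Re]{Re} D.~Reutter, \textsl{Semisimple four-dimensional topological field theories cannot detect exotic smooth structure}, J.~Topol. \textbf{16} (2023).

\bibitem[RS]{RS} D.~Reutter, C.~Schommer-Pries, \textsl{Semisimple field theories detect stable diffeomorphism}, arXiv:2206.10031.

\bibitem[Sc]{Sc} A.~Schrijver, \textsl{Characterizing partition functions of the spin model by rank growth}, Indag. Math. \textbf{24} (2013).

\bibitem[TV]{TV} V.~Turaev, O.~Viro, \textsl{State sum invariants of 3-manifolds and quantum $6j$-symbols}, Topology \textbf{31} (1992).

\bibitem[Ye]{Ye} D.~Yetter, \textsl{TQFT's from homotopy 2-types}, J.~Knot Theory Ramifications \textbf{2} (1993).

\end{thebibliography}

\end{document}
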